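\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\Aff}{{\mathbb{A}}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Sw}{\operatorname{Sw}}
\newcommand{\Car}{\operatorname{Car}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\pit}{\pi_1^{\mathrm{t}}}

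\begin{document}
\title[A Riemann existence theorem in characteristic $p$]{A Riemann existence theorem in characteristic $p$ for rank two and reflection local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{The problem}
Riemann's existence theorem describes the covers of a complex curve of genus $g$, branched at $r$ given points, by the finite quotients of a surface group. Denote the profinite completion of this group by $\Pi$. Grothendieck \cite{sga1} showed that the tame fundamental group $\pit(C)$ of an $r$-pointed curve of genus $g$ in characteristic $p$ is a quotient of $\Pi$, and that all quotients of order prime to $p$ survive. The problem is to say which of the others do. It is open even for the generic curve (see \cite{hops}, \cite{osserman}).

The usual way to construct covers is to degenerate $C$ and patch \cite{saidi}, \cite{hs}. Osserman asked whether every tame cover of the generic pointed line has such a degeneration, and Bouw \cite{bouw} showed that some do not. Exact answers are known in special situations. Raynaud \cite{raynaud} and Wewers \cite{wewers3} study three branch points when $p$ divides the order of the group just once. Osserman \cite{osserman} and Bouw and Osserman \cite{bo} treat certain covers of genus $0$ whose local monodromies are single cycles. Katz \cite{katz} constructs the hypergeometric local systems, which are rigid. Closest to this note is the work of Bouw and Wewers \cite{bw}. They count the covers of $\PP^1$ with $4$ branch points, for groups whose Sylow $p$-subgroup has order $p$ and a dihedral normalizer. Their Cusp Principle says that a degenerate cover has bad reduction exactly when $p$ divides the order of the monodromy at the node.

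In this note we solve the problem for two-dimensional representations in every genus, and for representations of higher dimension whose local monodromies are reflections. The coefficient field $E$ is $\overline\FF_\ell$ or $\overline\QQ_\ell$, for any prime $\ell\ne p$. By a {\em reflection} we mean an invertible matrix which differs from a scalar by a matrix of rank at most $1$; this includes transvections. An element of a compact subgroup of $\GL_n(E)$ is {\em $p$-regular} if the closed subgroup it generates has order prime to $p$. Assume that $2g-2+r>0$ and $p>n$, and consider the representations $\rho:\Pi\to\GL_n(E)$ of one of the following kinds:
\begin{enumerate}
\item $n\le2$, with $g$ and $r$ arbitrary;
\item $g=0$, and the monodromy is a reflection at all the punctures, except possibly the first and the last;
\item $g=1$, and the monodromy is a reflection at all the punctures.
\end{enumerate}
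Fix a decomposition of the surface into pairs of pants. In cases (2) and (3), choose it so that each pair of pants contains one of the punctures where a reflection is required. We show (Theorem \ref{Th:main}) that for every curve $C$ in an explicit dense open substack of $\cM_{g,r}\otimes\FF_p$, and a suitable specialization map $\Pi\to\pit(C)$,
\begin{quote}
{\em $\rho$ factors through $\pit(C)$ if and only if it is $p$-regular around the punctures and along the curves of the decomposition.}
\end{quote}
For instance, in case (2) the tame local systems correspond to the tuples of matrices with $A_1\cdots A_r=1$, where $A_2,\ldots,A_{r-1}$ are reflections, and every $A_i$ and every partial product $A_1\cdots A_i$ is $p$-regular.

Some features of this answer should be pointed out:
\begin{enumerate}
\item[(a)] the power of $p$ dividing the order of the monodromy group is {\bf unrestricted}, and the Sylow $p$-subgroups {\bf need not be cyclic};
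\item[(b)] it includes {\bf projective curves of every genus} $g\ge2$;
\item[(c)] the open substack is {\bf independent of $\ell$ and of the monodromy group}, so it contains curves over finite fields;
\item[(d)] for these covers Osserman's question has a {\bf positive answer}, and {\bf one degeneration} serves for all of them.
\end{enumerate}
Point (c) contrasts with Tamagawa's theorem \cite{tamagawa}: when $3g-3+r>0$, the specialization map from the generic curve to a curve over $\overline\FF_p$ is never an isomorphism. We do not describe the whole group $\pit(C)$. Section \ref{Sec:examples} shows that the criterion becomes false if either $p>n$ or the condition on reflections is dropped.

The main task is to exclude inseparable degenerations. We look at a point of the skeleton where the wild inertia is deepest, and find there a multivalued differential with small poles which is killed by a power of the Cartier operator. On a pair of pants there is no room for such a differential. These differentials are Kato's refined Swan conductors \cite{kato89}, and they play the role of the deformation data of \cite{raynaud}, \cite{wewers3}. The method of following breaks and their partial sums along an analytic curve comes from the theory of $p$-adic differential equations \cite{kedlaya}, \cite{pp}; for \'etale sheaves see Ramero \cite{ramero} and Bah \cite{bah}. In rank less than $p$ the facts we need have short proofs, which we include.

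\section{Ordinary curves}
\subsection{Definitions.}
Fix a prime $p$ and a positive integer $n<p$. Let $k$ be an algebraically closed field of characteristic $p$. Our pointed curves come with a distinguished subset $R$ of the marked points. For a marked point $x$ and $j\ge1$ set
$$e_j(x)=\begin{cases}\min(j-1,1)& x\in R,\\ j-1& x\notin R.\end{cases}$$

\begin{definition}
A {\em spectral datum} on a smooth projective pointed curve $(C,x_i)$ over $k$ is a polynomial
$$\Phi=\xi^n+q_1\xi^{n-1}+\cdots+q_n,\qquad q_j\in H^0\Big(C,\omega_C^{j}\big(\textstyle\sum_i e_j(x_i)x_i\big)\Big),$$
where the $q_j$ are not all zero. It is {\em nilpotent} if each of its roots is killed by a power of the Cartier operator $\Car$. The pointed curve is {\em $n$-ordinary} if it has no nilpotent spectral datum.
\end{definition}

The roots are rational differentials on a Galois cover of $C$ of degree dividing $n!$, which is therefore tame. For $n=1$ we recover ordinary curves in the usual sense. We call a stable pointed curve $n$-ordinary if its normalized components are, the preimages of the nodes being treated as marked points outside $R$.

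Given a point $v\in C$ with uniformizer $t$, we write $\ord_v$ for any extension of the valuation at $v$ to the cover, with $\ord_v t=1$.

\begin{lemma}\label{Lem:residue}
Let $\Phi$ be a polynomial as above, where the $q_j$ are only assumed to be rational. Assume that every root $\lambda$ is killed by a power of $\Car$ and satisfies $\ord_v(\lambda/\dlog t)\ge0$. Then $\ord_v q_j\ge1-j$ for all $j$.
\end{lemma}

{\bf Proof.} On a tame cover $\dlog t$ has a simple pole above $v$. A form killed by a power of $\Car$ has no residues, hence no simple poles. So $\ord_v(\lambda/\dlog t)>0$ for every root, and $q_j/(\dlog t)^j$ vanishes at $v$. \qed

\begin{lemma}\label{Lem:line}
There are no spectral data on $\PP^1$ with two marked points. There are none on $\PP^1$ with three marked points, provided that $n\le2$ or that one of the points is in $R$.
\end{lemma}

{\bf Proof.} A nonzero $j$-differential has at least $2j$ poles. In the three situations we allow at most $2(j-1)$ poles, at most $3(j-1)$ with $j\le2$, and at most $2(j-1)+1$. \qed

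\subsection{The ordinary locus.}
\begin{lemma}\label{Lem:open}
The $n$-ordinary curves form an open substack $U\subset\cM_{g,r}\otimes\FF_p$. If there is an $n$-ordinary stable curve of type $(g,r)$, then $U$ is dense.
\end{lemma}

{\bf Proof.} We first express nilpotence by equations. A nonzero root of a spectral datum is a regular differential on the normalization of a component of the curve $\Phi=0$. This curve lies in the total space of $\omega_C(\sum x_i)$ and has degree $n$ over $C$. So the genus of the component is at most some $N=N(g,r,n)$, and the root is killed by a power of $\Car$ if and only if it is killed by $\Car^N$.

Choose an \'etale coordinate $t$ on an open subset of $C$. Write the roots as $f_i\,dt$ and set $h_j=\sum_i f_i^{1+jp^N}$. This is a weighted homogeneous polynomial in the functions $q_1/dt,\ldots,q_n/dt^n$. We have
$$\Car^N(h_j\,dt)=\sum_i f_i^j\,\Car^N(f_i\,dt).$$
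The multiplicities of the roots are prime to $p$. By Vandermonde's determinant, $\Phi$ is nilpotent if and only if the left hand side vanishes for $0\le j<n$. In terms of Hasse derivatives this reads
\begin{equation}\label{Eq:nilp}
\partial_t^{[p^N-1]}h_j=0,\qquad 0\le j<n.
\end{equation}

The spaces containing the $q_j$ have constant dimension, and form vector bundles on $\cM_{g,r}\otimes\FF_p$. Equations (\ref{Eq:nilp}) define a closed subset of the associated weighted projective bundle. Its image is closed, and is the complement of $U$.

Now smooth an $n$-ordinary stable curve over the valuation ring of an algebraically closed, real valued field of characteristic $p$. Suppose the generic fiber has a nilpotent datum. Replacing $q_j$ by $c^jq_j$, we may assume that all the $q_j$ extend over the stable model, with $\omega$ the dualizing sheaf, and that they do not all vanish on some component $Y$ of the special fiber. Equations (\ref{Eq:nilp}) specialize to $Y$. At a node $q_j|_Y$ has a pole of order at most $j$, hence at most $j-1$ by Lemma \ref{Lem:residue}. We get a nilpotent datum on the normalization of $Y$, a contradiction. So $U$ is nonempty, and it is dense since $\cM_{g,r}\otimes\FF_p$ is irreducible. \qed

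\section{Wild inertia on an analytic curve}
\subsection{Notation.}
Let $K=k((\pi^{\RR}))$ be the field of Hahn series. It is algebraically closed and spherically complete, and $|K^*|=\RR_{>0}$. Thus, for a smooth projective curve $C$ over $K$, every non-classical point $x$ of the Berkovich curve $C^{\mathrm{an}}$ is of type $2$. Denote by $\cH(x)$ its complete residue field and by $C_x$ its residue curve over $k$.

The branches at $x$ correspond to the points $v\in C_x(k)$. Given $v$, we choose a rational function $t$ with $|t|_x=1$ which reduces to a uniformizer at $v$. For small $s>0$ we write $x_s$ for the point along the branch where $\log|t|=-s$. If $h$ is a rational function with $|h|_x=1$, then $\log|h|_{x_s}=-s\ord_v\bar h$ for small $s$.

We use two standard facts. First, $\cH(x)$ is stable \cite[5.3.2]{bgr}. So a finite extension has an orthonormal basis, inertia groups are $p$-groups, and extensions of degree prime to $p$ are unramified. Second, finite \'etale covers of the germ of $C^{\mathrm{an}}$ at $x$ are equivalent to finite \'etale $\cH(x)$-algebras \cite[3.4.1]{berkovich}.

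\subsection{Characters.}
This subsection adapts \cite{brylinski} and \cite{kato89} to the field $L=\cH(x)$. Choose $u\in L$ of norm $1$ with $d\bar u\ne0$. Then $1,u,\ldots,u^{p-1}$ is an orthonormal basis of $L$ over $L^p$. Set $|h\,du|=|h|$; this norm on differentials does not depend on $u$. We have $|dh|\le|h|$, with equality when $h$ is {\em pure}, namely in the $L^p$-span of $u,\ldots,u^{p-1}$.

By Artin--Schreier--Witt theory, a Galois character $\chi$ of $L$ of order dividing $p^\kappa$ is represented by a Witt vector $a=(a_0,\ldots,a_{\kappa-1})$, unique modulo $(F-1)W_\kappa(L)$. Set
$$|a|=\max_j|a_j|^{p^{\kappa-1-j}},\qquad Da=\sum_j a_j^{p^{\kappa-1-j}-1}da_j.$$
Then $|\cdot|$ is an ultrametric norm on $W_\kappa(L)$ with $|Fa|=|a|^p$. The map $D$ is additive, kills the image of $F$, and satisfies $|Da|\le|a|$.

\begin{definition}
The {\em depth} $b(\chi)$ is the infimum of $\max(0,\log|a|)$ over all representatives $a$. A representative is {\em good} if $|Da|>\max(1,|a|^{1/p})$.
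\end{definition}

Clearly $b(\chi\chi')\le\max(b(\chi),b(\chi'))$, with equality if the two depths differ.

\begin{lemma}\label{Lem:characters}
\begin{enumerate}
\item If $a$ is good then $b(\chi)=\log|Da|$. Fix $c\in K$ with $|c|=|Da|$. The reduction $\lambda(\chi)$ of $Da/c$ does not depend on the good representative, and is killed by a power of $\Car$.
\item If $b(\chi)>0$ there is a good representative.
\item $b(\chi)=0$ if and only if $\chi$ is unramified.
\end{enumerate}
\end{lemma}

{\bf Proof.} Split the first coordinate of $a$ into a $p$-th power and a pure element, subtract, and use induction on $\kappa$. This gives
$$a=Fw+a',\qquad |w|^p\le|a|,\quad|a'|\le|a|,$$
where $a'$ has pure coordinates. Then $Da=Da'$. We claim that $|Da'|=|a'|$. Indeed, after division by a constant of norm $|a'|$, the form $Da'$ reduces to a nonempty sum of terms $h_i^{p^i}\dlog h_i$, with distinct $i<\kappa$ and $dh_i\ne0$. The Cartier operator lowers $i$ by $1$, and kills the term with $i=0$. So the sum is killed by $\Car^\kappa$. It is not zero, since for the largest $i$ its image under $\Car^i$ is $dh_i$.

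Let $a$ be good. Then $|w|<|a'|$. The representative $a''=w+a'$ therefore satisfies $|a''|=|Da''|=|Da|$ and $|Da''-Da|<|Da|$. Suppose another representative $a''+(F-1)y$ has norm at most $|a''|$. Then $|y|<|a''|$, so its image under $D$ has the same leading term as $Da''$. This proves (1).

For (2), choose $a$ with $\log|a|<p\,b(\chi)$. Then $\log|w|<b(\chi)$. Since $w+a'$ represents $\chi$, we get $\log|Da|=\log|a'|\ge b(\chi)$, and $a$ is good.

It follows from (1) and (2) that $b(\chi)$ and $\lambda(\chi)$ are independent of $\kappa$, and are unchanged by unramified extensions of $L$.

An unramified character has a representative of norm at most $1$. Suppose $\chi$ is ramified. Passing to a power of $\chi$ and to an unramified extension of $L$ does not increase the depth, so we may assume that $\chi$ has order $p$. A generator $\tau$ of the Galois group acts trivially on the residue field of the extension. Using an orthonormal basis we find $\theta<1$ with $|\tau z-z|\le\theta|z|$ for all $z$ in the extension. If $y^p-y=a$ for a representative $a$, then $1=|\tau y-y|\le\theta|y|$. Hence $|a|\ge\theta^{-p}$, which proves (3). \qed

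\subsection{Local systems.}
Let $V$ be an $\overline\FF_\ell$-local system of rank $n<p$ on a dense open subset of $C$. It is trivialized by a Galois cover $X\to C$ with finite group $G\subset\GL(V)$. Let $y$ be a point above $x$, with decomposition group $G_y$ and inertia group $P$.

Since $n<p$, the $p$-group $P$ acts on $V$ through characters. Let $H\subset G_y$ be the subgroup fixing each of these characters. It contains $P$, and is normal of index prime to $p$. If a character has multiplicity $m$, the determinant of its isotypic component extends its $m$-th power to $H$. As $m$ is prime to $p$, the character itself extends to a character $\chi$ of $H$ of $p$-power order. Thus
\begin{equation}\label{Eq:decomp}
V|_H=\bigoplus\chi\otimes T_\chi,\qquad\text{with $P$ acting trivially on each }T_\chi.
\end{equation}

Let $z$ be the image of $y$ in $X/H$, and view each $\chi$ as a Galois character of $\cH(z)$. The {\em depths} $b_1,\ldots,b_n$ of $V$ at $x$ are the numbers $b(\chi)$, repeated $\dim T_\chi$ times. When $b_i>0$ we also have a form $\lambda_i$; we use the same constant $c$ for equal depths. By Lemma \ref{Lem:characters} these data do not depend on the extensions $\chi$ or on the trivializing cover. The group $G_y/H$ permutes the $\lambda_i$ of a given depth $b>0$. Therefore the coefficients of
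$$\Phi_b=\prod_{b_i=b}(\xi-\lambda_i)$$
are rational pluridifferentials on $C_x$. The part of depth $0$ is $T=V^P$, which defines a local system on a dense open subset of $C_x$.

\begin{lemma}\label{Lem:slopes}
Let $v$ be a branch at $x$. For small $s$ the depths of $V$ at $x_s$ have the form $b_i+\mu_is$, where
\begin{enumerate}
\item the $\mu_i$ with $b_i=0$ are nonnegative, and their sum is the Swan conductor $\Sw_v(T)$;
\item if $b_i>0$, then $\mu_i=-\ord_v(\lambda_i/\dlog t)$, that is, $\mu_i+1=-\ord_v(\lambda_i/dt)$.
\end{enumerate}
\end{lemma}

{\bf Proof.} Near $x$ the local system depends only on the $G_y$-module $V$, and $T$ is a direct summand. Choose a branch at $y$ above $v$, and let $H_1$ be the Sylow $p$-subgroup of its stabilizer. The image $w$ of this branch in $X/H_1$ is tamely ramified over $v$, say with index $e$. So we may compute depths along $w$.

On $X/H_1$ the system $T$ is a sum of characters $\vartheta$ of $H_1/P$, which are characters of the residue field. Represent $\vartheta$ by a Witt vector over the residue field, each coordinate of which is either regular at $w$ or has a pole of order $m_j$ prime to $p$. By \cite{brylinski}, $\Sw_w(\vartheta)$ is the largest of the numbers $p^{\kappa-1-j}m_j$, or $0$ if there are no poles. A lift $a$ of this vector to rational functions represents $\vartheta$ near the image of $y$. If there are no poles, then $|a|\le1$ above $x_s$. Otherwise the numbers $p^{\kappa-1-j}m_j$ are distinct, so that above $x_s$ one coordinate dominates, and $\log|Da|=\log|a|=s\Sw_w(\vartheta)/e$. Summing over $\vartheta$ gives (1).

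For (2) we use (\ref{Eq:decomp}). The map $X/H\to C$ is tame along the branch, so we may compute depths on $X/H$, where $\dlog t$ has norm $1$ at $z$ and along the branch. Let $b(\chi)>0$. Approximate a good representative at $z$ by a vector $a$ of rational functions. Then $a$ represents $\chi$ near $z$, and by continuity it stays good along the branch. The depth of $\chi$ there is $\log|Da/\dlog t|$, which has the stated slope. By (1), the depths of $T_\chi$ tend to $0$ with $s$, so they do not affect those of $\chi\otimes T_\chi$. \qed

\medskip
In particular the depths are continuous and piecewise linear on every compact segment of non-classical points.

\subsection{Discs.}
Let $\Delta$ be an open disc which is a connected component of $C^{\mathrm{an}}\smallsetminus\{x\}$. Assume that $V$ is lisse on $\Delta$, except possibly at one classical point, where it is tame with monodromy $A$. To an open or closed disc $B\subset\Delta$ of positive radius we attach three numbers:
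\begin{itemize}
\item $d(B)$ is $\rank(A-1)$ if $B$ contains the puncture, and $0$ otherwise;
\item $h(B)$ is the dimension of the space of sections of $V$ over $B$, with the puncture removed;
\item $\mu(B)$ is the sum of the slopes $\mu_i$ at the boundary point along the branch into $B$ if $B$ is open, and minus their sum along the outward branch if $B$ is closed.
\end{itemize}
The following inequality is a form of the Deligne--Kato formula for vanishing cycles \cite{kato87}.

\begin{lemma}\label{Lem:disc}
We have $n+\mu(B)\le d(B)+h(B)$.
\end{lemma}

{\bf Proof.} Call $B$ bad if the inequality fails. Small discs around a classical point are not bad: there $V$ is trivialized by a tame Kummer cover, so $\mu=0$ and $n=d+h$. The three numbers do not change if an open disc is shrunk slightly or a closed disc is enlarged slightly. Since $K$ is spherically complete, the intersection of a chain of bad discs is therefore a bad disc. If bad discs exist, Zorn's lemma gives a minimal one $B$, and it must be closed.

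Let $B_a$, for $a\in\Aff^1(k)$, be the residue discs of $B$. None of them is bad. At the boundary point of $B$ write $V=W\oplus T$, where $T$ is the part of depth $0$, and let $m$ and $n-m$ be the ranks. Denote by $\mu_a(W)$ the sum of the slopes of $W$ along the branch $a$. The product of all the $\lambda_i$ is an $m$-differential on $\PP^1$. By Lemma \ref{Lem:slopes}, $\sum_{a\in\PP^1}(\mu_a(W)+m)=2m$, with almost all terms zero. Hence
$$n+\mu(B)=n-m-\Sw_\infty(T)+\sum_{a\in\Aff^1}(\mu_a(W)+m).$$
The inequality for $B_a$ says that
$$\mu_a(W)+m\le d(B_a)-\big(n-m-h(B_a)+\Sw_a(T)\big).$$

A section over $B_a$ is invariant under the stabilizer of a branch above $a$, and this stabilizer contains $P$. So these sections form a subspace of the inertia invariants of $T$ at $a$. By the last inequality this subspace is all of $T$ for almost all $a$. The subspaces are thus the stalks of a constructible sheaf $T'$ on $\Aff^1_k$, generically equal to $T$. By the Grothendieck--Ogg--Shafarevich formula,
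\begin{align*}
n+\mu(B)-d(B)&\le n-m-\Sw_\infty(T)-\sum_a\big(n-m-h(B_a)+\Sw_a(T)\big)\\
&=\dim H^0(\Aff^1,T')-\dim H^1(\Aff^1,T').
\end{align*}
A section of $T'$ gives a section of $V$ near the boundary point of $B$ which extends over every $B_a$. So the right hand side is at most $h(B)$, and $B$ is not bad. \qed

\medskip
By twisting we can apply this to the deepest part of $V$ alone. Let $v$ be the branch at $x$ pointing into $\Delta$.

\begin{lemma}\label{Lem:poles}
Let $b$ be the largest depth of $V$ at $x$, and assume $b>0$. If $V$ is lisse on $\Delta$, the coefficients of $\Phi_b$ are regular at $v$. If $A$ is a reflection, they have at most simple poles at $v$.
\end{lemma}

{\bf Proof.} Set $\nu=0$ in the first case and $\nu=1$ in the second. Let $J$ be the set of $i$ with $b_i=b$ and $\mu_i>-1$. By Lemma \ref{Lem:slopes} it is enough to show that $\sum_{i\in J}(\mu_i+1)\le\nu$.

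Choose $t$ to be a coordinate on $\Delta$ vanishing at the puncture, if there is one. Twisting by a tame Kummer character of $t$ does not change the depths, so we may assume $d(\Delta)\le\nu$. Fix a small $s>0$. At $x_s$ the depths indexed by $J$ are greater than $b-s>0$, and the others are at most $b-s$.

Let $\cL$ be a nontrivial rank one system attached to the cover $y^p-y=ct$. Choose $c\in K$ with $\log|c|$ slightly larger than $b$. Then the depth $\log|c|-s$ of $\cL$ at $x_s$ strictly separates the two groups of depths, and its slope is $-1$. Along the branch from $x_s$ into the disc $B=\{\log|t|<-s\}$, the system $V\otimes\cL$ thus has the slopes $\mu_i$ for $i\in J$, and all its other slopes are $-1$. Its depths there are positive, so it has no sections over $B$. Lemma \ref{Lem:disc} gives
$$n+\sum_{i\in J}\mu_i-(n-|J|)\le\nu,$$
as required. \qed

\subsection{The maximum principle.}
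Let $\cC$ be a stable pointed curve over $\cO_K$ with smooth generic fiber $C$. A tame cover of $C$ has {\em admissible reduction} if the normalization of $\cC$ in it is a tame admissible cover. This means that it is \'etale away from the nodes and the markings, and is a union of Kummer covers of degree prime to $p$ over the annulus of each node and the disc of each marking. For smooth $\cC$ this is good reduction.

\begin{proposition}\label{Prop:max}
Assume that the special fiber of $\cC$ is $n$-ordinary. Let $V$ be a tame $\overline\FF_\ell$-local system of rank $n<p$ on the complement of the marked points in $C$, whose monodromy at each point of $R$ is a reflection. Then the cover $X\to C$ trivializing $V$ has admissible reduction.
\end{proposition}

{\bf Proof.} Let $\Gamma\subset C^{\mathrm{an}}$ be the skeleton of $\cC$, including an infinite leg towards each marked point. Let $\beta(x)$ be the largest depth of $V$ at $x\in\Gamma$. This function is continuous, and it vanishes far out on the legs since $V$ is tame. We claim that $\beta=0$.

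Otherwise $\beta$ attains a maximum $b>0$ at some point $x$. Mark on $C_x$ the points which correspond to branches of $\Gamma$. Multiply $\Phi_b$ by a power of $\xi$ to get a polynomial $\Phi$ of degree $n$, with coefficients $q_j$. Its roots are not all zero, and by Lemma \ref{Lem:characters} they are killed by a power of $\Car$. We examine the poles of the $q_j$.

An unmarked point of $C_x$ corresponds to a disc on which $V$ is lisse. By Lemma \ref{Lem:poles} the $q_j$ are regular there. At a marked point $v$, every $\mu_i$ with $b_i=b$ satisfies $\mu_i\le0$, because $x$ is a maximum. By Lemmas \ref{Lem:slopes} and \ref{Lem:residue} we get $\ord_vq_j\ge1-j$. Finally, if $x$ is a vertex and $v$ is the leg of a point of $R$, then $\ord_vq_j\ge-1$ by Lemma \ref{Lem:poles}.

If $x$ is a vertex, $\Phi$ is therefore a nilpotent spectral datum on a normalized component of the special fiber, contrary to the assumption. If not, $\Phi$ is a spectral datum on $\PP^1$ with two marked points, contrary to Lemma \ref{Lem:line}. This proves the claim.

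By Lemma \ref{Lem:characters}(3) the inertia groups above $\Gamma$ are now trivial. By Lemma \ref{Lem:slopes}(1) the covers of the residue curves are tame along the branches of $\Gamma$. The rest of the punctured curve is a disjoint union of open discs $\Delta$. For each of them $\mu(\Delta)\ge0$, so Lemma \ref{Lem:disc} gives $h(\Delta)=n$, and the cover splits over $\Delta$. Thus the normalization of $\cC$ in $X$ is \'etale away from the nodes and markings. Over the annuli and punctured discs the cover is tame at every point, hence Kummer by \cite[6.3.5]{berkovich}. \qed

\section{The existence theorem}
\subsection{Specialization.}
For a smooth pointed curve over a complete local domain with algebraically closed residue field of characteristic $p$, there is a specialization map from $\pit$ of the geometric generic fiber onto $\pit$ of the special fiber. It preserves inertia generators at the markings, and is an isomorphism on maximal prime-to-$p$ quotients \cite[XIII]{sga1}.

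\begin{lemma}\label{Lem:kernel}
The kernel $N$ of a specialization map has no nontrivial finite quotient of order prime to $p$. Consequently a representation over $E$ is trivial on $N$ as soon as its semisimplified reduction modulo $\ell$ is.
\end{lemma}

{\bf Proof.} Let $\varphi$ be a map from $N$ onto such a quotient. Choose an open normal subgroup $M$ of the source of the specialization map with $M\cap N\subset\ker\varphi$. Then $\varphi$ extends to $MN$. This open subgroup corresponds to a tame cover with good reduction, whose own specialization map is $MN\to MN/N$. So $\varphi$ is trivial. In the second statement the image of $N$ is a pro-$\ell$ group, hence trivial. \qed

\subsection{One pair of pants.}
Let $\Pi_Y$ be the profinite fundamental group of a pair of pants $Y$, with boundary loops $\gamma_0\gamma_1\gamma_\infty=1$. Let $N_Y$ be the kernel of a specialization map from $\Pi_Y$ to the tame fundamental group of $\PP^1\smallsetminus\{0,1,\infty\}$ over $\overline\FF_p$. The next lemma is a consequence of results of Levelt and Katz.

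\begin{lemma}\label{Lem:pants}
Let $\rho:\Pi_Y\to\GL_n(E)$ be a representation. Assume that the three elements $\rho(\gamma_i)$ are $p$-regular and that one of them is a reflection. Then $\rho(N_Y)=1$.
\end{lemma}

{\bf Proof.} By Lemma \ref{Lem:kernel} we may assume that $E=\overline\FF_\ell$ and that $\rho$ is irreducible. If $n=1$ the image has order prime to $p$, so let $n\ge2$. Say $\rho(\gamma_1)$ is a reflection. Twisting by a character of order prime to $p$, we may assume $\rank(\rho(\gamma_1)-1)=1$.

The matrices $\rho(\gamma_0)$ and $\rho(\gamma_\infty^{-1})$ then differ by a matrix of rank $1$, and by irreducibility they have no common eigenvalue. By Levelt's theorem, a pair with these two properties is conjugate to the pair of companion matrices of its characteristic polynomials. See \cite[3.3 and 3.5]{bh}; the proofs are valid over any algebraically closed field.

Lift the two lists of eigenvalues to roots of unity in $\overline\QQ_\ell$ of order prime to $\ell p$. The loops $\gamma_0$ and $\gamma_\infty^{-1}$ map to the same generator of $\pit(\mathbb G_m)$, so we obtain two disjoint lists of $n$ tame characters. By \cite[8.4.2]{katz} there is a tame local system of rank $n$ on $\PP^1\smallsetminus\{0,1,\infty\}$ over $\overline\FF_p$ with these characters at $0$ and at $\infty$, whose monodromy at $1$ differs from the identity by a matrix of rank at most $1$. Reduce it modulo $\ell$ and pull it back to $\Pi_Y$. By Levelt's theorem the result is isomorphic to $\rho$. \qed

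\subsection{Gluing.}
Fix $g,r$ with $2g-2+r>0$, a subset $R$ of the punctures, and a pants decomposition. We call the decomposition {\em adapted} if $n\le2$, or if every pair of pants contains a puncture in $R$. Such decompositions exist in the three cases of Section 1: take a chain of pairs of pants in case (2), and a cycle in case (3). A continuous representation $\Pi\to\GL_n(E)$ has {\em type $R$} if its monodromy at each puncture in $R$ is a reflection. It is {\em regular} if it is $p$-regular on all the boundary loops of all the pairs of pants. Reduction modulo $\ell$ preserves type $R$, and a representation is regular if and only if its reduction is.

Assume that the decomposition is adapted. Let $C_0$ be the stable curve over $\overline\FF_p$ obtained by pinching its curves. By Lemma \ref{Lem:line} it is $n$-ordinary, so the open substack $U$ of Lemma \ref{Lem:open} is dense.

Let $C_\eta$ be the geometric generic fiber of the universal deformation of $C_0$ in characteristic $p$. We recall what the deformation theory of tame admissible covers gives (\cite{saidi}, \cite{wewers}; see \cite{in} for characteristic $0$). Lifting the deformation to the Witt vectors and specializing, we get surjections
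$$\Pi\longrightarrow\pit(C_\eta)\longrightarrow Q,$$
where $Q$ classifies the covers of $C_\eta$ with admissible reduction. Both $\Pi$ and $Q$ are fundamental groups of graphs of profinite groups on the dual graph of $C_0$. The map $\Pi\to Q$ is induced by $\Pi_Y\to\Pi_Y/N_Y$ on the vertex groups, and by the maximal prime-to-$p$ quotient of $\widehat\ZZ$ on the edge groups. Its kernel is therefore the closed normal subgroup generated by the $N_Y$.

Let $\rho$ have type $R$. If $\rho$ is regular, Lemma \ref{Lem:pants} applies to every pair of pants; note that for $n\le2$ every invertible matrix is a reflection. So $\rho$ factors through $Q$, and in particular through $\pit(C_\eta)$.

Conversely, assume that $\rho$ factors through $\pit(C_\eta)$. The deformation ring of $C_0$ is a power series ring. Embed it in $\cO_K$ by sending the variables to powers of $\pi$ with positive, rationally independent exponents. We obtain a stable curve over $\cO_K$ with special fiber $C_0$, whose generic fiber is a base change of $C_\eta$. By Proposition \ref{Prop:max} the reduction of $\rho$ modulo $\ell$ factors through $Q$. Hence $\rho$ is regular.

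Finally, let $C$ be a point of $U$ over an algebraically closed field $k$. Embed its deformation ring over $k$ in $\cO_K$ in the same way. We get a smooth curve over $\cO_K$ with special fiber $C$, whose generic fiber is again the generic curve. Tame fundamental groups are invariant under extension of algebraically closed fields, so we have a specialization map $\pit(C_\eta)\to\pit(C)$. By Proposition \ref{Prop:max} and Lemma \ref{Lem:kernel}, every representation of $\pit(C_\eta)$ of type $R$ factors through it.

Composing with $\Pi\to\pit(C_\eta)$, we arrive at our result.

\begin{theorem}\label{Th:main}
Let $p>n$ and fix an adapted pants decomposition. The $n$-ordinary curves form a dense open substack $U\subset\cM_{g,r}\otimes\FF_p$. For every geometric point $C$ of $U$ there is a surjection $\sigma:\Pi\to\pit(C)$, taking the loops around the punctures to inertia generators at the marked points, with the following property. For every prime $\ell\ne p$, a representation of $\Pi$ of type $R$ in $\GL_n(\overline\FF_\ell)$ or $\GL_n(\overline\QQ_\ell)$ factors through $\sigma$ if and only if it is regular.
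\end{theorem}

\begin{remark}
Let $G\subset\GL_n(E)$ be a finite group, for instance a classical group in characteristic $\ell$ or a complex reflection group. The tame $G$-covers of $C$ whose inertia at $R$ is generated by reflections correspond to the regular surjections $\Pi\to G$ of type $R$, up to conjugation in $G$. So their number is given by a finite group-theoretic count. Over the generic curve, all of them have admissible reduction at $C_0$.
\end{remark}

\section{Curves with few moduli}\label{Sec:examples}
We work out the smallest cases, which also show the need for each hypothesis.

{\sc Case 1:} $g=0$, $r=4$, $n=2$ and $p$ odd.

Let the marked points be $0,1,\infty,a$. A spectral datum has $q_1=0$, and $q_2$ is a multiple of $dx^2/x(x-1)(x-a)$. Its roots are regular differentials on the elliptic curve $y^2=x(x-1)(x-a)$. So $U$ is the set of $a$ for which this elliptic curve is ordinary. For each such $a$, the tame local systems of rank $2$ correspond to the quadruples with $A_1A_2A_3A_4=1$ for which the $A_i$ and $A_1A_2$ are $p$-regular. This agrees with the count in \cite{bw} for the groups treated there.

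The open set cannot be enlarged. Let $s,s'$ be involutions generating a dihedral group of order $2p$ in $\GL_2(E)$. The quadruple $(s,s,s',s')$ is regular. A corresponding cover would give an \'etale $\ZZ/p$-cover of the elliptic curve, and there is none in the supersingular case.

{\sc Case 2:} $g=1$, $r=1$, the marked point in $R$, and any $n<p$.

No function on an elliptic curve has a single simple pole. So the roots of a spectral datum are constant multiples of the invariant differential, and $U$ is the locus of ordinary elliptic curves. On each of them, the tame local systems with a reflection at the origin correspond to the pairs $(A,B)$ such that $A$ is $p$-regular and the commutator $[A,B]$ is a $p$-regular reflection.

{\sc Case 3:} $g=0$, $r=4$ and $p=n=2$.

Here the criterion fails for the generic curve. Suppose it holds for one decomposition, and hence by symmetry for all. Consider $G=\SL_2(\FF_3)\subset\GL_2(E)$. Two distinct conjugate elements $u,v$ of order $3$ generate $G$, and their product has order $6$. Place $u,u^{-1},v,v^{-1}$ at the punctures $1,3,2,4$. This is regular for the decomposition $\{1,3\}\,|\,\{2,4\}$. We get a $G$-cover with inertia of order $3$, whose quotient with group $\ZZ/3$ has type $(1,1,-1,-1)$.

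Now use the decomposition $\{1,2\}\,|\,\{3,4\}$. The same cover is given by a regular quadruple of elements of order $3$, with $A_1$ conjugate to $A_2$ and $A_3$ conjugate to $A_4$. Since $A_1A_2$ has odd order, $A_1=A_2$ and $A_3=A_4$. These generate a cyclic group, a contradiction.

{\sc Case 4:} $g=0$, $r=3$, $n=3$, $p\ge5$ and $R$ empty.

The group $(\ZZ/p)^2\rtimes\ZZ/3$ has a faithful monomial representation of dimension $3$, and is generated by three elements of order $3$ with product $1$. This triple is regular. A corresponding cover would give an \'etale $(\ZZ/p)^2$-cover of an elliptic curve in characteristic $p$, which is impossible. So the criterion can fail when the decomposition is not adapted.

\subsection{Speculations about other local monodromies.}
Proposition \ref{Prop:max} reaches a little further than Theorem \ref{Th:main}. For $n=3$ and $R$ empty, the only spectral data on the three-pointed line are $\xi^3+c\,dx^3/x^2(x-1)^2$. Their roots are regular differentials on the elliptic curve $y^3=x(x-1)$, which is ordinary exactly when $p\equiv1\bmod3$. For these primes, then, every tame $\overline\FF_\ell$-local system of rank $3$ on a generic curve has admissible reduction at $C_0$. What is missing is a description of the rank $3$ systems on a single pair of pants, and Case 4 shows that regularity is not enough.

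In higher rank a pair of pants carries families of spectral data. One may hope to describe the local systems which degenerate inseparably in terms of the nilpotent ones, together with rank one systems on the curves $\Phi=0$. We have no result in this direction.

\end{document}
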